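\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{formula}{}[section]
\newtheorem{propos}[formula]{Proposition}
\newtheorem{corollary}[formula]{Corollary}
\newtheorem{lemma}[formula]{Lemma}
\newtheorem{theorem}[formula]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[formula]{Definition}
\newtheorem{example}[formula]{Example}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\g}{{\mathfrak g}}
\newcommand{\m}{{\mathfrak m}}
\newcommand{\f}{{\mathfrak f}}
\newcommand{\p}{{\mathfrak p}}
\newcommand{\K}{{\mathbb K}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cP}{{\mathcal P}}

\title{The growth functions of Lie algebras and Carnot algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine all growth functions of finitely generated Lie algebras over an arbitrary field, up to a linear rescaling of the argument. A function is equivalent to the growth function of an infinite-dimensional Lie algebra if and only if it is equivalent to
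$$
n\mapsto\sum_{2^k\le n}a_k,\qquad\text{where}\qquad a_k\ge 2^k,\quad a_{k+1}\le a_k^2 .
$$
Every such function is realized by a naturally graded Lie algebra (Carnot algebra) with two generators. This is the Lie counterpart of the Bell--Zelmanov theorem on associative algebras. The necessity follows from a new inequality, which bounds all components of a Carnot algebra above degree $n$ in terms of the components of degrees $n,\dots,2n-1$ alone.
\end{abstract}

\maketitle

\section*{Introduction}

Let a Lie algebra $\g$ be generated by a finite-dimensional subspace. Its growth function $F_\g(n)$ is the dimension of the span of all commutators of length at most $n$ in the generators. A change of generators replaces $F_\g$ by an equivalent function, where $F\sim G$ means that $F(n)\le G(Cn)$ and $G(n)\le F(Cn)$ for some $C\in\N$ and all $n$. Passing to the associated graded algebra shows that every growth function is that of a naturally graded Lie algebra, or Carnot algebra,
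$$
\g=\bigoplus_{i\ge1}\g_i,\qquad [\g_1,\g_i]=\g_{i+1},\qquad F_\g(n)=\dim\g_1+\dots+\dim\g_n .
$$
The same numbers occur as the growth vectors of equiregular distributions in sub-Riemannian geometry \cite{Mon}.

The slowest infinite-dimensional example is Vergne's algebra $\m_0$ \cite{V}, with $F(n)=n+1$. The fastest are the free Lie algebras. Shalev and Zelmanov \cite{ShZ1,ShZ2} began the study of narrow algebras, whose components have bounded dimension. Millionshchikov \cite{Mill} classified the Carnot algebras with $\dim\g_i+\dim\g_{i+1}\le3$ and found among them a continuum of central extensions $\m_0^S$ of $\m_0$. Farther from $\m_0$, many particular types of growth have been constructed. Petrogradsky \cite{P1} showed that every real number $\sigma\ge1$ is the Gelfand--Kirillov dimension of a Lie algebra, and that there are whole scales of intermediate growth. Oscillating examples appear in \cite{P2,GZ}. The subject of this paper is the general question: \emph{which functions are growth functions of Lie algebras?}

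For associative algebras the answer is known. Smoktunowicz and Bartholdi \cite{SB} realized increasing submultiplicative functions up to a polynomial factor. Bell and Zelmanov \cite{BZ} then proved that the superlinear growth types are exactly those of the functions whose increments $f(n)=F(n)-F(n-1)$ satisfy
$$
f(n)\ge n+1,\qquad f(m)\le f(n)^2\quad (n\le m\le 2n).
$$
The first condition is Bergman's gap theorem. The second holds because a long word can be cut into short ones.

Both conditions fail for Lie algebras. A long commutator need not split into commutators of comparable length, and the sequence $\dim\g_i$ is far from submultiplicative. It can equal $1$ for $2\le i\le 2n$ and then exceed a large power of $n$ in a degree proportional to $n$ (Example \ref{ex-sharp}). The obvious upper bound passes through the enveloping algebra. It loses too much, since $U(\m_0)$ already grows like $e^{\sqrt n}$ \cite{Sm}. We are not aware of an earlier description of the growth functions of Lie algebras.

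Our first result is a substitute for submultiplicativity.

\medskip
\noindent{\bf Theorem \ref{thm-ineq}.} {\it Let $\g$ be a Carnot algebra and let $b=\dim\g_n+\dots+\dim\g_{2n-1}$. Then
$$
\dim\g_n+\dots+\dim\g_N\le(2b)^{2N/n}\qquad\text{for all } N\ge n .
$$}

Neither the number of generators nor the components below degree $n$ enter this bound. Our main result says that, up to equivalence, it is the only restriction on the growth of an infinite-dimensional Lie algebra, apart from the fact that no component vanishes.

\medskip
\noindent{\bf Theorem \ref{thm-main}.} {\it Let $\K$ be any field. For a nondecreasing function $F\colon\N\to\N$ the following are equivalent.
\begin{enumerate}
\item $F$ is equivalent to the growth function of an infinite-dimensional finitely generated Lie algebra over $\K$.
\item $F$ is equivalent to the growth function of an infinite-dimensional Carnot algebra over $\K$ with two generators.
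\item $F(n)\sim\sum_{2^k\le n}a_k$ for some integers $a_0,a_1,\dots$ with $a_k\ge2^k$ and $a_{k+1}\le a_k^2$.
\end{enumerate}}
\medskip

In the same terms, the superlinear growth types of associative algebras are obtained by replacing $2^k$ with $4^k$ in the lower bound for $a_k$. This one change accounts for the entire difference between the two classes. The theorem concerns growth types and not isomorphism classes: all infinite-dimensional algebras of finite width fall into the single type $a_k\approx 2^k$.

The paper is organized as follows. Section \ref{s1} contains the definitions and a lemma on numerical sequences. In Section \ref{s2} we prove the inequality. The idea is that the abelianization of the ideal $\oplus_{i\ge n}\g_i$ has a basis indexed by \emph{commutative} monomials, and such monomials can be cut into pieces; the basis comes from the classical argument with standard monomials, which goes back to Macaulay \cite{Mac}. Section \ref{s3} deals with Carnot algebras defined by sets of words. These sets are built by repeated doubling, an idea taken from \cite{SB}. In Section \ref{s4} we construct an algebra of prescribed growth, and in Section \ref{s5} we prove the main theorem. Section \ref{s6} contains the comparison with associative algebras and some other consequences.

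\section{Carnot algebras and their growth functions}\label{s1}

Throughout, $\K$ is an arbitrary field.

\begin{definition}
A \emph{Carnot algebra} is a graded Lie algebra $\g=\oplus_{i\ge1}\g_i$ with $\dim\g_1<\infty$ and $[\g_1,\g_i]=\g_{i+1}$ for all $i$. It may be infinite-dimensional. Its growth function is $F_\g(n)=\sum_{i\le n}\dim\g_i$.
\end{definition}

If a Carnot algebra is infinite-dimensional, then $\dim\g_1\ge2$ and $\g_i\neq0$ for all $i$.

\begin{example}
The algebra $\m_0$ has the basis $x,y_1,y_2,\dots$, with $\deg x=1$, $\deg y_i=i$ and
$$
[x,y_i]=y_{i+1},\qquad [y_i,y_j]=0 .
$$
It is a Carnot algebra with $F_{\m_0}(n)=n+1$.
\end{example}

\begin{propos}\label{prop-gr}
The growth function of a finitely generated Lie algebra is the growth function of a Carnot algebra.
\end{propos}

\begin{proof}
Let $V_n$ be the span of the commutators of length at most $n$ in the generators, and let $V_0=0$. The Jacobi identity gives $[V_i,V_j]\subset V_{i+j}$ and $V_{n+1}=V_n+[V_1,V_n]$. Hence $\oplus_n V_n/V_{n-1}$ is a Carnot algebra with growth function $\dim V_n$.
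\end{proof}

\begin{definition}
A sequence of integers $a=(a_0,a_1,\dots)$ is \emph{admissible} if
$$
a_k\ge2^k,\qquad a_{k+1}\le a_k^2\qquad(k\ge0).
$$
We put $A_k=a_0+\dots+a_k$, and $F_a(n)=A_k$ for $2^k\le n<2^{k+1}$.
\end{definition}

Note that $a_0\ge2$, since $a_0^2\ge a_1\ge2$. One should think of $a_k$ as the total dimension of the components whose degree is about $2^k$.

\begin{example}
For real $\sigma\ge1$ the sequence $a_k=\lceil2^{\sigma(k+1)}\rceil$ is admissible, and $F_a(n)\sim\lceil n^\sigma\rceil$. The sequence $a_k=2^{2^k}$ gives exponential growth.
\end{example}

The next lemma turns a sequence that is admissible up to a bounded delay into an admissible one.

\begin{lemma}\label{lem-greedy}
Let $b_0\ge2$ and $b_k\ge2^k$ be integers, and put $B_k=b_0+\dots+b_k$. Suppose that
\begin{equation}\label{eq-delay}
B_k-B_j\le b_j^{\,2^{k-j+3}}\qquad(0\le j<k).
\end{equation}
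Then there are an admissible sequence $a$ with $a_0=2$ and an integer $c$ such that
$$
A_k\le B_k\le A_{k+c}\qquad(k\ge0).
$$
If $b_k\ge4^k$ for all $k$, then also $a_k\ge4^k$ for all $k$.
\end{lemma}

\begin{proof}
Put $a_0=2$ and
$$
a_k=\min\,(a_{k-1}^2,\;B_k-A_{k-1})\qquad(k\ge1).
$$
Then $A_k\le B_k$ for all $k$, and so $a_k\ge\min(a_{k-1}^2,b_k)$. By induction $a_k\ge2^k$, and $a_k\ge4^k$ under the additional hypothesis. Thus $a$ is admissible. Note that $a_i=a_{i-1}^2$ whenever $i\ge1$ and $A_i<B_i$.

Choose $c\ge4$ with $2^c\ge16\log_2b_0$, and fix $k$. If $A_i<B_i$ for all $i\le k+c$, then
$$
a_{k+c}=2^{2^{k+c}}\ge b_0^{\,2^{k+4}}\ge b_0+b_0^{\,2^{k+3}}\ge B_k .
$$
Otherwise let $j\le k+c$ be the largest index with $A_j=B_j$. If $j\ge k$, then $A_{k+c}\ge B_j\ge B_k$. If $j<k$, then $a_j\ge b_j$, because $A_j=B_j$ and $A_{j-1}\le B_{j-1}$. All later terms up to $a_{k+c}$ are obtained by squaring. Hence
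$$
A_{k+c}\ge A_j+a_{k+c}\ge B_j+b_j^{\,2^{k+c-j}}\ge B_k
$$
by (\ref{eq-delay}).
\end{proof}

\section{Narrow components and the subsequent growth}\label{s2}

Fix a Carnot algebra $\g$ and an integer $n\ge1$. Consider the ideal
$$
{\mathfrak k}=\bigoplus_{i\ge n}\g_i
$$
and its abelianization $M={\mathfrak k}/[{\mathfrak k},{\mathfrak k}]$. This is a graded module over the finite-dimensional Lie algebra $\g/{\mathfrak k}$. It is generated by $M_n=\g_n$, since $\g_{i+1}=[\g_1,\g_i]$.

Choose a homogeneous basis $q_1,\dots,q_r$ of $\g/{\mathfrak k}$ and a basis $v_1,\dots,v_s$ of $\g_n$. For $\alpha\in{\mathbb Z}_{\ge0}^r$ put
$$
q^\alpha=q_1^{\alpha_1}\cdots q_r^{\alpha_r}\in U(\g/{\mathfrak k}),\qquad|\alpha|=\sum_l\alpha_l,\qquad w(\alpha)=\sum_l\alpha_l\deg q_l .
$$
By the Poincar\'e--Birkhoff--Witt theorem the elements $q^\alpha v_i$ span $M$. We call $n+w(\alpha)$ the \emph{weight} of the pair $(\alpha,i)$; it is the degree of $q^\alpha v_i$.

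Order the pairs first by $|\alpha|$, then by $i$, and then lexicographically by $\alpha$. Every pair has finitely many predecessors. The order of two pairs is preserved when the same vector is added to both exponents.

\begin{definition}
A pair $(\alpha,i)$ is \emph{standard} if $q^\alpha v_i$ is not a linear combination of the elements $q^\gamma v_j$ with $(\gamma,j)<(\alpha,i)$.
\end{definition}

\begin{lemma}\label{lem-standard}
\begin{enumerate}
\item There are at most $\dim\g_m$ standard pairs of weight $m$.
\item If $(\alpha+\beta,i)$ is standard, where $\alpha,\beta\in{\mathbb Z}_{\ge0}^r$, then $(\alpha,i)$ is standard.
\item The sum $\dim\g_n+\dots+\dim\g_N$ is at most the number of nonempty finite sequences of standard pairs of total weight at most $N$.
\end{enumerate}
\end{lemma}

\begin{proof}
The elements $q^\alpha v_i$ with $(\alpha,i)$ standard form a homogeneous basis of $M$. This gives (1).

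For (2), suppose that $q^\alpha v_i=\sum c_{\gamma,j}\,q^\gamma v_j$, the sum being over pairs $(\gamma,j)<(\alpha,i)$. Apply $q^\beta$ to both sides. For every $\gamma$, the difference $q^\beta q^\gamma-q^{\beta+\gamma}$ is a linear combination of monomials $q^\delta$ with $|\delta|<|\beta|+|\gamma|$. Hence $q^{\alpha+\beta}v_i$ is a combination of the elements $q^{\gamma+\beta}v_j$ and of elements $q^\delta v_j$ with $|\delta|<|\alpha+\beta|$. All the corresponding pairs precede $(\alpha+\beta,i)$, so this pair is not standard.

For (3), lift the above basis of $M$ to homogeneous elements of ${\mathfrak k}$. They generate ${\mathfrak k}$, since ${\mathfrak k}$ is positively graded. Therefore ${\mathfrak k}$ is spanned by the commutators $[z_1,[z_2,\dots,[z_{t-1},z_t]\dots]]$ in these elements.
\end{proof}

\begin{theorem}\label{thm-ineq}
Let $\g$ be a Carnot algebra and let $b=\dim\g_n+\dots+\dim\g_{2n-1}$. Then
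$$
\dim\g_n+\dots+\dim\g_N\le(2b)^{2N/n}\qquad\text{for all } N\ge n .
$$
\end{theorem}

\begin{proof}
We may assume that $b\ge1$. Call a standard pair of weight less than $2n$ a \emph{block}. There are at most $b$ blocks.

Let $(\alpha,i)$ be a standard pair of weight $m=n+w(\alpha)$. Each factor of $q^\alpha$ has degree at most $n-1$. Read the factors from left to right and collect them into consecutive groups of total degree at most $n-1$, making each group as long as possible. This gives a decomposition
$$
\alpha=\alpha^{(1)}+\dots+\alpha^{(t)},\qquad w(\alpha^{(l)})\le n-1,\qquad w(\alpha^{(l)})+w(\alpha^{(l+1)})\ge n .
$$
For $\alpha=0$ we take $t=1$. It follows that
$$
t\le\frac{2w(\alpha)}{n}+1\le\frac{2m}{n}.
$$
By Lemma \ref{lem-standard}(2), each $(\alpha^{(l)},i)$ is a block. The sequence of these blocks determines $(\alpha,i)$.

Now take a sequence of standard pairs of total weight at most $N$. Replace each pair by its sequence of blocks, and mark the first block of each pair. We obtain a sequence of at most $2N/n$ blocks, some of them marked, from which the original sequence can be recovered. The first block is always marked. So the number of possibilities is at most
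$$
\sum_{1\le t\le2N/n}2^{t-1}b^t\le(2b)^{2N/n},
$$
and Lemma \ref{lem-standard}(3) completes the proof.
\end{proof}

\begin{corollary}\label{cor-narrow}
If $\dim\g_i\le d$ for $n\le i<2n$, then $\dim\g_N\le(2dn)^{2N/n}$ for all $N\ge n$.
\end{corollary}

\begin{remark}
The theorem includes finite-dimensional Carnot algebras. It therefore applies to growth vectors of equiregular distributions. It also applies to the torsion-free ranks of the lower central factors of any finitely generated group $G$, because ${\rm gr}\,G\otimes{\mathbb Q}$ is a Carnot algebra.
\end{remark}

\section{Carnot algebras defined by sets of words}\label{s3}

Let $\f$ be the free Lie algebra on $x,y$, regarded as a subalgebra of the free associative algebra on $x,y$. A \emph{subword} always means a nonempty string of consecutive letters.

\begin{definition}
Let $\cL$ be a set of nonempty words in $x,y$ that contains $x$ and $y$ and is closed under taking subwords. Denote by $I(\cL)\subset\f$ the space of Lie polynomials in which no word of $\cL$ occurs. Put $\g(\cL)=\f/I(\cL)$.
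\end{definition}

The words outside $\cL$ span an ideal of the free associative algebra, so $I(\cL)$ is a graded ideal of $\f$. Thus $\g(\cL)$ is a Carnot algebra. It is the Lie algebra generated by $x$ and $y$ in the monomial algebra with basis $\cL$. For example, if $\cL$ consists of the words containing $y$ at most once, then $\g(\cL)=\m_0$.

Order the words lexicographically, with $x<y$. A \emph{Lyndon word} is a word that is smaller than each of its proper suffixes. We use the following fact \cite[Theorem 5.1]{Reu}: for each Lyndon word $u$ there is an element of $\f$ equal to $u$ plus a linear combination of larger words of the same length.

\begin{lemma}\label{lem-lyndon}
\begin{enumerate}
\item The dimension of $\g(\cL)_m$ is at least the number of Lyndon words of length $m$ in $\cL$.
\item For $m\ge2$, it exceeds by at most one the number of words of length $m$ in $\cL$ that contain $y$ at least twice.
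\item A word is Lyndon if it ends in $y$ and begins with a run of letters $x$ longer than each of its other runs of letters $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
The Lie polynomials attached to distinct Lyndon words of $\cL$ keep their distinct smallest words in the monomial algebra. So they are linearly independent there, which proves (1). The algebra $\g(\cL)$ is also graded by the degree in $y$. For $m\ge2$, the part of $\f_m$ of degree at most one in $y$ is spanned by $({\rm ad}\,x)^{m-1}y$. This proves (2). In (3), every proper suffix reaches a letter $y$ earlier than the word itself does.
\end{proof}

\begin{example}\label{ex-sharp}
Let $\cL$ consist of the words in which any two letters $y$ are separated by at least $2n$ letters $x$. Then $\g(\cL)$ coincides with $\m_0$ in degrees at most $2n$. The set $\cL$ contains the $n^s$ Lyndon words
$$
x^{3n}yx^{j_1}y\cdots x^{j_s}y,\qquad2n\le j_l<3n .
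$$
Hence $F_{\g(\cL)}(N)\ge n^s$ for $N=3n(s+1)+1$. So the exponent in Corollary \ref{cor-narrow} is sharp up to a constant factor, even for $d=1$.
\end{example}

From here to the end of Section \ref{s4} we fix an admissible sequence $a$ with $a_0=2$. For $k\ge2$ put
$$
e_k=\left\lceil\tfrac1{16}\log_2a_k\right\rceil,\qquad w_k=2^{e_k}.
$$
Since $a$ is admissible and $4\le a_2\le16$, we have
\begin{equation}\label{eq-w}
w_2=2,\qquad w_{k+1}\le w_k^2,\qquad w_k^{16}\ge a_k .
\end{equation}
Call an index $k\ge2$ \emph{narrow} if $w_k\le2^{k-1}$, and \emph{wide} otherwise. The index $2$ is narrow.

We define a set $W_k$ of $w_k$ words of length $2^k$ by induction on $k$.
\begin{itemize}
\item If $k$ is narrow, then $W_k=\{x^jy\,x^{2^k-1-j}\mid0\le j<w_k\}$.
\item If $k$ is wide, then $W_k$ is any set of $w_k$ words of the form $uu'$ with $u,u'\in W_{k-1}$. Such a set exists by (\ref{eq-w}).
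\end{itemize}
Every word of $W_k$ contains $y$. Let $\cL_k$ be the set of all subwords of finite products of words from $W_k\cup\{x^{2^k}\}$.

\begin{lemma}\label{lem-large}
For $k\ge2$, the components of $\g(\cL_k)$ of degrees $2^{k+4}<m\le2^{k+5}$ have total dimension at least $a_k$.
\end{lemma}

\begin{proof}
For $u_1,\dots,u_{16}\in W_k$, take the word $x^{2^{k+4}}u_1\cdots u_{16}$ and delete the letters $x$ at its end. This gives $w_k^{16}\ge a_k$ distinct words of $\cL_k$, with lengths in the stated range. In each of them the first run of letters $x$ has length at least $2^{k+4}$, and the other runs have length less than $2^{k+1}$. Now apply Lemma \ref{lem-lyndon}.
\end{proof}

The algebras $\g(\cL_k)$ are large in high degrees. We show next that their low-degree parts all fit into a single small algebra.

\begin{definition}
Let $\cP$ consist of all words containing $y$ at most once, together with all words of $\cL_k$ of length at most $2^{k-1}$, for every $k\ge2$. This set is closed under taking subwords. Put $\p=\g(\cP)$.
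\end{definition}

\begin{lemma}\label{lem-small}
For $i\ge1$, at most $a_i/4$ words of $\cP$ contain $y$ at least twice and have length $m$ with $2^{i-1}<m\le2^i$. Consequently
\begin{equation}\label{eq-p}
\dim\p_1=a_0,\qquad\sum_{2^{i-1}<m\le2^i}\dim\p_m\le a_i\quad(i\ge1).
\end{equation}
\end{lemma}

\begin{proof}
Suppose that such a word $u$ exists. It belongs to some $\cL_k$ with $2^{i-1}<m\le2^{k-1}$, so $k\ge i+1$. Let $l\le k$ be the largest narrow index not exceeding $k$. For $l\le j\le k$, every word of $W_k$ is a product of words of $W_j$. Hence $\cL_k\subset\cL_j$ for these $j$.

In a word of $W_l$ the only letter $y$ lies in the first half. So in a word of $\cL_l$ the positions of any two letters $y$ differ by more than $2^{l-1}$. Applying this to $u$, we get $2^{l-1}<2^i$, that is, $l\le i$. Thus $i\ge2$, the word $u$ lies in $\cL_i$, and the index $i+1$ is wide. The last fact gives
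$$
2^i<w_{i+1}\le w_i^2 .
$$
In particular $w_i\ge4$ and $e_i\ge2$. Then $\log_2a_i>16(e_i-1)\ge8e_i$, so $a_i>w_i^8$.

Since $m\le2^i$, the word $u$ is a subword of a product of two words of $W_i\cup\{x^{2^i}\}$, and we may assume that it starts in the first. It is determined by these two words, its starting position and its length. The number of possibilities is at most
$$
(w_i+1)^2\cdot2^i\cdot2^i\le4w_i^6\le\frac{w_i^8}{4}\le\frac{a_i}{4}.
$$
By Lemma \ref{lem-lyndon}(2), the sum in (\ref{eq-p}) is at most $2^{i-1}+a_i/4\le a_i$.
\end{proof}

\begin{remark}
If all indices are narrow, the proof shows that $\p=\m_0$. This covers the range between linear and quadratic growth, where there is no associative model.
\end{remark}

\section{Carnot algebras of prescribed growth}\label{s4}

We now enlarge $\p$ step by step. The $k$-th step borrows from $\g(\cL_k)$ exactly as many dimensions as are still missing.

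\begin{theorem}\label{thm-real}
Let $a$ be an admissible sequence with $a_0=2$. There is a Carnot algebra $\g$ with two generators such that
$$
F_\g(2^k)\le A_k\le F_\g(2^{k+5})\qquad(k\ge0).
$$
In particular $F_\g\sim F_a$.
\end{theorem}

\begin{proof}
We construct graded ideals $I(\cP)=I_1\supset I_2\supset\cdots$ of $\f$. Write $F_k$ for the growth function of $\f/I_k$. The ideals will have the following properties.
\begin{itemize}
\item[(a)] For $k\ge2$, the ideals $I_k$ and $I_{k-1}$ coincide outside the degrees $2^{k-1}<m\le2^{k+5}$.
\item[(b)] For $k\ge1$ we have $F_k(2^{k+5})\ge A_k$. Equality holds if $k\ge2$ and $I_k\ne I_{k-1}$.
\end{itemize}
Property (b) holds for $k=1$, because $\p$ maps onto $\m_0$ and $A_1\le6$.

Let $k\ge2$ and put $d=A_k-F_{k-1}(2^{k+5})$. If $d\le0$, take $I_k=I_{k-1}$. Suppose that $d>0$, and consider
$$
J=I_{k-1}\cap I(\cL_k).
$$
All words of $\cL_k$ of length at most $2^{k-1}$ belong to $\cP$. So in degrees at most $2^{k-1}$ we have $I_{k-1}\subset I(\cP)\subset I(\cL_k)$, and $J$ coincides with $I_{k-1}$ in these degrees.

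The algebra $\f/J$ maps onto both $\f/I_{k-1}$ and $\g(\cL_k)$. Use the first map in degrees at most $2^{k+4}$ and the second in higher degrees. By (b) and Lemma \ref{lem-large},
$$
F_{\f/J}(2^{k+5})\ge F_{k-1}(2^{k+4})+a_k\ge A_k .
$$
Hence the components of $I_{k-1}/J$ of degree at most $2^{k+5}$ have total dimension at least $d$. Let $m\le2^{k+5}$ be the least integer for which the components of degree at most $m$ have total dimension at least $d$.

Define $I_k$ to be $J$ in degrees below $m$, and $I_{k-1}$ in degrees above $m$. In degree $m$, take a subspace between $J_m$ and $(I_{k-1})_m$ such that $\dim I_{k-1}/I_k=d$. Bracketing with $x$ or $y$ raises the degree by one, so $I_k$ is an ideal. It satisfies (a) and (b).

Put $I=\cap_kI_k$ and $\g=\f/I$. Since $I\subset I_k$, property (b) gives $F_\g(2^{k+5})\ge A_k$ for $k\ge1$. Both required inequalities are clear for $k=0$.

It remains to prove the upper bound for $k\ge1$. By (a), $I$ coincides with $I_k$ in degrees at most $2^k$, so $F_\g(2^k)=F_k(2^k)$. If $I_k=I_1$, this number is at most $A_k$ by (\ref{eq-p}). Otherwise let $j\le k$ be the last index with $I_j\ne I_{j-1}$. Then $I_k=I_j$, and $F_j(2^{j+5})=A_j$ by (b). By (a), the algebra $\f/I_j$ coincides with $\p$ in degrees above $2^{j+5}$. Using (\ref{eq-p}) again, we obtain
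$$
F_k(2^k)\le A_j+\sum_{j+5<i\le k}a_i\le A_k .
$$
Finally, the two bounds give $F_\g(n)\le F_a(2n)$ and $F_a(n)\le F_\g(32n)$ for all $n$.
\end{proof}

\section{The main theorem}\label{s5}

\begin{theorem}\label{thm-main}
Let $\K$ be any field. For a nondecreasing function $F\colon\N\to\N$ the following are equivalent.
\begin{enumerate}
\item $F$ is equivalent to the growth function of an infinite-dimensional finitely generated Lie algebra over $\K$.
\item $F$ is equivalent to the growth function of an infinite-dimensional Carnot algebra over $\K$ with two generators.
\item $F\sim F_a$ for an admissible sequence $a$.
\end{enumerate}
\end{theorem}

\begin{proof}
Clearly (2) implies (1).

Assume (1). By Proposition \ref{prop-gr}, we may take $F=F_\g$ for an infinite-dimensional Carnot algebra $\g$. Put
$$
b_k=\sum_{2^k\le i<2^{k+1}}\dim\g_i,\qquad B_k=b_0+\dots+b_k=F_\g(2^{k+1}-1).
$$
Then $b_0\ge2$ and $b_k\ge2^k$. For $j<k$, Theorem \ref{thm-ineq} with $n=2^j$ and $N=2^{k+1}$ gives
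$$
B_k-B_j\le(2b_j)^{2^{k-j+2}}\le b_j^{\,2^{k-j+3}}.
$$
By Lemma \ref{lem-greedy} there is an admissible sequence $a$ with $A_k\le B_k\le A_{k+c}$. Hence $F_\g(n)\le F_a(2^cn)$ and $F_a(n)\le F_\g(2n)$, which is (3).

Assume (3). For $j<k$ we have
$$
A_k-A_j\le\sum_{j<i\le k}a_j^{\,2^{i-j}}\le a_j^{\,2^{k-j+1}} .
$$
So Lemma \ref{lem-greedy} applies to the sequence $b_k=a_k$. It gives an admissible sequence $a'$ with $a'_0=2$ and $F_{a'}\sim F_a$. Theorem \ref{thm-real}, applied to $a'$, now gives (2).
\end{proof}

\begin{remark}
Condition (3) does not involve $\K$. So the set of growth types of Lie algebras is the same over all fields.
\end{remark}

\section{Comparison with associative algebras and other consequences}\label{s6}

The arguments above also give the Bell--Zelmanov theorem \cite{BZ} in the following form, which is convenient for comparing the two classes of algebras.

\begin{propos}\label{prop-ass}
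The superlinear growth types of finitely generated associative algebras are exactly those of the functions $F_a$, where $a$ is admissible and $a_k\ge4^k$ for all $k$.
\end{propos}

\begin{proof}
We work with algebras without a unit, which does not affect the growth types. As in Proposition \ref{prop-gr}, it suffices to consider graded algebras $R=\oplus_{i\ge1}R_i$ generated by $R_1$.

If $R$ has superlinear growth, then $\dim R_i\ge i+1$ for all $i$, by Bergman's theorem (see \cite[Chapter 2]{KL}). So the numbers $b_k=\sum_{2^k\le i<2^{k+1}}\dim R_i$ satisfy $b_0\ge2$ and $b_k\ge4^k$. The inequality of Theorem \ref{thm-ineq} holds for $R$, since a word of length at least $n$ is a product of words with lengths between $n$ and $2n-1$. Now apply Lemma \ref{lem-greedy}, as in the proof of Theorem \ref{thm-main}.

Conversely, let $a_k\ge4^k$. By Lemma \ref{lem-greedy} we may assume that $a_0=2$. Repeat the proof of Theorem \ref{thm-real} in the free associative algebra, with monomial algebras in place of the algebras $\g(\cL)$. Only the verification of (\ref{eq-p}) changes. The words that contain $y$ at most once and have length $2^{i-1}<m\le2^i$ number at most
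$$
2^{i-1}(2^i+1)\le\tfrac34\,4^i\le\tfrac34\,a_i .
$$
By Lemma \ref{lem-small}, there are at most $a_i/4$ other words of $\cP$ in this range.
\end{proof}

Thus every associative growth type is a Lie growth type. A superlinear Lie growth type is associative exactly when its sequence can be chosen with $a_k\ge4^k$.

The answer becomes simpler if one also ignores constant factors in the values. Write $F\approx G$ if $F(n)\le CG(Cn)$ and $G(n)\le CF(Cn)$ for some $C$ and all $n$.

\begin{corollary}\label{cor-coarse}
Up to the relation $\approx$, the growth functions of infinite-dimensional finitely generated Lie algebras are exactly the nondecreasing functions $G\colon\N\to\N$ with
$$
G(n)\ge n,\qquad G(2n)\le G(n)^2 .
$$
\end{corollary}

\begin{proof}
If $a$ is admissible, then $G=2F_a$ has these properties, because $A_k\ge2^k$ and $A_{k+1}\le A_k+A_k^2$.

Conversely, given $G$, put $G_k=G(2^k)$, $G_{-1}=0$ and
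$$
b_k=G_k-G_{k-1}+2^k+\left\lceil\sqrt{G_k}\,\right\rceil .
$$
From $G_k\ge2^k$ we get $k+1\le2\sqrt{G_k}$, and hence $G_k\le B_k\le7G_k$. Also $b_j\ge2$ and $G_j\le b_j^2$. So for $j<k$
$$
B_k\le7\,G_j^{\,2^{k-j}}\le7\,b_j^{\,2^{k-j+1}}\le b_j^{\,2^{k-j+3}}.
$$
Lemma \ref{lem-greedy} and Theorem \ref{thm-real} give a Carnot algebra with $F_\g\approx G$.
\end{proof}

For associative algebras, Greenfeld \cite{Gr} showed that submultiplicativity does not suffice under the finer relation $\sim$. That is why Theorem \ref{thm-main} is stated in terms of the increments $a_k$.

Our last corollary shows how far the growth of a Lie algebra can oscillate. Compare the examples in \cite{P2,GZ}.

\begin{corollary}
\begin{enumerate}
\item Let $\g$ be a nonzero finitely generated Lie algebra. If $\liminf\frac1n\log F_\g(n)=0$, then $\lim\frac1n\log F_\g(n)=0$.
\item Let $h\colon\N\to\N$ satisfy $\frac1n\log h(n)\to0$. Over every field there is a Carnot algebra $\g$ with two generators such that $F_\g(n)\le4n$ for infinitely many $n$, and $F_\g(n)\ge h(n)$ for infinitely many $n$.
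\end{enumerate}
\end{corollary}

\begin{proof}
(1) By Proposition \ref{prop-gr} and Theorem \ref{thm-ineq}, for every $n$
$$
\limsup_{N\to\infty}\frac{\log F_\g(N)}{N}\le\frac{2\log\left(2F_\g(2n)\right)}{n}.
$$
By hypothesis the right-hand side takes arbitrarily small values.

(2) Start with $a_0=2$, and alternate long runs of the two rules $a_k=2^k$ and $a_k=a_{k-1}^2$. The resulting sequence is admissible. After a sufficiently long run of the first kind, $A_k\le2^{k+2}$. During a run of the second kind that starts from $a_j$ we have $a_k\ge2^{2^{k-j}}$, and this exceeds $h(2^{k+5})$ for large $k$. Now apply Theorem \ref{thm-real}.
\end{proof}

\begin{remark}
Theorem \ref{thm-ineq} uses the whole range of degrees from $n$ to $2n-1$. We do not know whether a single component suffices, that is, whether $\dim\g_N\le(2n\dim\g_n)^{CN/n}$ for all $N\ge n$, with an absolute constant $C$.
\end{remark}

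\end{document}
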